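# Exact dynamic LIS by patience sorting: a short proof of a deterministic $O(\sqrt n\log^4 n)$ bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kociumaka and Seddighin showed that the length of a longest increasing subsequence can be maintained, correctly with high probability, in $O(n^{2/3}\log^4 n)$ time per update. We give a short, self-contained proof of a stronger theorem: the length can be maintained deterministically in $O(\sqrt n\log^4 n)$ worst-case time per update. The only tool used without proof is the balanced search tree.

## 1. Introduction

In the *dynamic LIS problem*, an initially empty sequence undergoes insertions and deletions at arbitrary positions. A substitution is a deletion followed by an insertion. After each update we must report the length of a longest strictly increasing subsequence (LIS). Throughout, $n$ is the current length of the sequence.

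**Previous results.** Chen, Chu and Pinsker [3] gave an exact algorithm whose update time depends on the LIS length and is linear in the worst case. Approximation algorithms appear in [7, 8, 10]. To my knowledge, the best exact bound is the main theorem of Kociumaka and Seddighin [8]. Their randomized algorithm has worst-case update time $O(n^{2/3}\log^4 n)$, and each answer is correct with probability at least $1-n^{-10}$.

I know of no other proof of that theorem. The proof in [8] combines:

- randomly sampled layers and a heavy–light decomposition;
- an adaptation of the data structure of [3];
- a generalization of Tiskin's semi-local LIS theory to slices of alignment graphs;
- unit-Monge matrix multiplication [13], range counting and the SMAWK algorithm;
- a deamortization lemma from [10].

We prove a stronger statement without invoking any of these.

> **Theorem.** Dynamic LIS can be solved exactly and deterministically in $O(\sqrt n\log^4 n)$ worst-case time per update. Values may repeat, and they are accessed only by comparisons.

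**The idea.** Patience sorting scans the sequence while maintaining a set whose final size is the LIS length. We cut the sequence into about $\sqrt n$ blocks and store this set at every block boundary. An update changes the set by at most two elements at the place where it occurs. Moreover, a one-element difference between two sets never grows during the rest of the scan. So it suffices to pass a one-element change through an unchanged block in polylogarithmic time. A binary tree per block does this.

**What is new, and credit.** The new contributions are this reduction of dynamic LIS to one-element changes, the resulting short proof, the exponent $1/2$, and the removal of randomness. The ingredients have known sources, although all are proved below.

- Lemma 1 is the classical invariant of patience sorting.
- Lemma 2 is the monotone coupling of Hammersley's process, where the differing element is called a second-class particle [1, 2].
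- Lemma 3 is the usual Monge structure of LIS in a range; see [13] and [5, §2]. Computing range-LIS tables by halving follows Tiskin [13]. Korogi [9] gives another elementary construction of such tables.
- The tree in Lemma 4 follows Overmars and van Leeuwen [11] and Russo [12]. Chen [4] also uses such a tree under additions to intervals of rows.

**Conventions.** We call sequences *words* and their entries *letters*, and we think of letters as real numbers. For a finite set $T$, write $T_{\le y}=\{t\in T:t\le y\}$, and similarly $T_{<y}$. To *toggle* $z$ in $T$ is to insert it if it is absent and delete it if it is present.

Every set is stored in a balanced search tree with subtree sizes, modified by path copying [6]. On a set of size $O(N)$, we can then toggle a value, count the elements in an interval, or select the $k$th smallest element in $O(\log N)$ worst-case time. Copying a set takes $O(1)$ time, since only the root pointer is copied.

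## 2. Patience sorting

For a finite set $T$ and a letter $a$, obtain $T\cdot a$ as follows: remove the least element of $T$ that is $\ge a$, if there is one, and then add $a$. For a word $B$, obtain $T\cdot B$ by applying the letters of $B$ from left to right.

**Lemma 1.** Let $W$ be the word that lists $T$ in increasing order and continues with $B$. Then $|(T\cdot B)_{\le y}|$ is the maximum length of an increasing subsequence of $W$ with all letters $\le y$.

*Proof.* We have $T\cdot B=\emptyset\cdot W$. Let $t_k$ be the least last letter of an increasing subsequence of $W$ of length $k$, when one exists. Then $t_1<t_2<\cdots$, and it suffices to show that $\emptyset\cdot W=\{t_1,t_2,\dots\}$.

We use induction on $|W|$. Append a letter $a$, and suppose exactly $j$ of the $t_k$ are less than $a$. The increasing subsequences ending at the new letter have lengths $1,\dots,j+1$. So $t_{j+1}$, which was $\ge a$ or undefined, becomes $a$, and no other $t_k$ changes. This is exactly the rule for applying $a$. ∎

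**Lemma 2.** If $T\subseteq U$, then $T\cdot B\subseteq U\cdot B$ and $|U\cdot B|-|T\cdot B|\le |U|-|T|$. In particular, toggling one value in $T$ toggles at most one value in $T\cdot B$.

*Proof.* It suffices to treat one letter $a$. Both resulting sets contain $a$. An element $t\ne a$ of $T$ survives exactly when $t<a$ or $T$ meets $[a,t)$, and then it also survives in $U$. A set grows by one if all its elements are less than $a$, and otherwise keeps its size. So if $U$ grows, then $T$ grows too. ∎

Now fix a nonempty word $B$ whose set of letters is $V=\{v_1<\dots<v_m\}$. For $1\le i\le m$, define

$$
S_i=\{v_1,\dots,v_{i-1}\}\cdot B,
\qquad
F_i(y)=\begin{cases}|T_{<v_i}|+|S_i\cap[v_i,y]| & \text{if } y\ge v_i,\\ -\infty&\text{if } y<v_i.\end{cases}
$$

The sets $S_i$ do not depend on $T$. By Lemma 2, $S_1\subseteq\dots\subseteq S_m\subseteq V$.

**Lemma 3.**

(a) $|(T\cdot B)_{\le y}|=\max\{\,|T_{\le y}|,\ F_1(y),\dots,F_m(y)\,\}$.

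(b) If $i<j$ and $F_i(y)<F_j(y)$, then $F_i(y')<F_j(y')$ for all $y'\ge y$.

*Proof.* (a) Consider the computation of $S_i$. A letter $a\ge v_i$ acts only on the elements $\ge v_i$. A letter $a<v_i$ is therefore always present already, and changes nothing. So the elements $\ge v_i$ of $S_i$ are obtained by applying just the letters $\ge v_i$ of $B$ to the empty set. By Lemma 1, $|S_i\cap[v_i,y]|$ is the maximum length of an increasing subsequence of $B$ with letters in $[v_i,y]$.

Now consider an increasing subsequence with letters $\le y$ of the word $W$ in Lemma 1. If it uses nothing from $B$, its length is at most $|T_{\le y}|$. If its first letter from $B$ is $v_i$, its length is at most $F_i(y)$. Conversely, the length $|T_{\le y}|$ is attained. Each finite $F_i(y)$ is attained too: list $T_{<v_i}$ and continue with a longest increasing subsequence of $B$ with letters in $[v_i,y]$.

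(b) Since $F_j(y)$ is finite, $y\ge v_j>v_i$. From $y$ to $y'$, the function $F_i$ grows by $|S_i\cap(y,y']|$ and $F_j$ grows by $|S_j\cap(y,y']|$. The second amount is at least the first, because $S_i\subseteq S_j$. ∎

## 3. Passing a change through a block

A *machine for $(T,B)$* stores a fixed nonempty word $B$, an *input* set $T$, and the *output* set $T\cdot B$. It has one operation: toggle a given value in the input, update the output, and report the value toggled in the output, if any. By Lemma 2 there is at most one such value.

**Lemma 4.** Suppose $|T|,|B|\le N$ at all times, where $N\ge2$. There is a machine that is built in $O(|B|\log^4N)$ time from $B$ and a search tree for $T$, and that performs each toggle in $O(\log^3N)$ time.

*Proof.* The machine also stores $V$, the sets $S_1,\dots,S_m$, and a balanced binary tree with leaves $1,\dots,m$ in order. For a node $u$, let $F_u$ be the pointwise maximum of the functions $F_i$ over the leaves $i$ below $u$.

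*Switches.* Let $u$ have left child $\ell$ and right child $r$. If $F_\ell(y)<F_r(y)$, then some leaf below $r$ beats every leaf below $\ell$ at $y$. By Lemma 3(b), it does so at every $y'\ge y$. Also, every $F_i$ equals $-\infty$ below $v_1$ and is constant on each of $[v_1,v_2),\dots,[v_m,\infty)$. Hence there is a *switch* $\theta_u\in V\cup\{\infty\}$ such that

$$F_\ell(y)<F_r(y)\iff y\ge\theta_u .$$

Each internal node stores its switch.

To evaluate $F_u(y)$, walk down from $u$, going right exactly when $y$ is at least the current switch. At the leaf $i$ reached, compute $F_i(y)$ by counting in $T$ and $S_i$. This takes $O(\log N)$ time. Consequently:

1. If the switches strictly below $u$ are correct, binary search in $V$ finds $\theta_u$ in $O(\log^2N)$ time.
2. If all switches are correct, evaluation at the root and Lemma 3(a) give $|(T\cdot B)_{\le y}|$ for any $y$ in $O(\log N)$ time.

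*Toggling $z$.* First toggle $z$ in $T$. This adds the same constant, $+1$ or $-1$, to every $F_i$ with $v_i>z$, and leaves the other $F_i$ unchanged. A switch can therefore change only at a node that has leaves of both kinds below it. All such nodes are ancestors of the first leaf $i$ with $v_i>z$. Recompute these $O(\log N)$ switches from the bottom up, in $O(\log^3N)$ time.

The old output $U$ is still stored. By Lemma 2, the new output $T\cdot B$ equals $U$ or differs from it in a single value $z'$. Thus

$$|(T\cdot B)_{\le y}|\ne|U_{\le y}|\iff z'\text{ exists and }y\ge z'.$$

We can test the left side in $O(\log N)$ time. If $z'$ exists, it belongs to $V$ or to the larger of the old and new inputs. Binary search in each of these two sets for the least value that passes the test. The smallest value found is $z'$; toggle it in $U$ and report it. If no value is found, the output is unchanged. This takes $O(\log^2N)$ time.

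*Building.* We first compute the sets $S_i$. If $|B|=1$, then $S_1=V$. Otherwise split $B$ into halves $B'$ and $B''$, and recursively build machines for $(\emptyset,B')$ and $(\emptyset\cdot B',B'')$. The output of the second machine is $\emptyset\cdot B=S_1$.

Insert $v_1,\dots,v_{m-1}$ one at a time into the input of the first machine, and pass each reported toggle to the second. After $v_i$ is processed, the second machine's output is $S_{i+1}$. Save a copy of each of $S_1,\dots,S_m$ as it appears, and then discard the two machines. Their inputs are always subsets of $V$, so the size bound $N$ applies to them.

Finally, compute all switches from the bottom up, and compute $T\cdot B$ by applying the letters of $B$ to a copy of $T$.

The work outside the recursive calls is $O(|B|\log^3N)$. There are $O(\log N)$ levels of recursion, and the words on each level have total length at most $|B|$. The total is $O(|B|\log^4N)$. ∎

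## 4. Proof of the theorem

Keep the sequence as a linked list of nonempty blocks $B_1,\dots,B_k$, together with their lengths. Block $B_j$ has a machine with input $\emptyset\cdot B_1\cdots B_{j-1}$, so each machine's output equals the next machine's input. By Lemma 1, the LIS length is the size of the last output, or $0$ if there are no blocks.

We change the partition in two ways:

- A *cut* splits a block at a given position, unless that position is already a boundary.
- A *join* replaces one or more consecutive blocks by one new block, their concatenation.

Each new block gets a new machine. Its input is a copy of its left neighbour's output, or $\emptyset$ if it has no left neighbour. Cuts and joins affect no other machine, because inputs depend only on prefixes of the sequence.

To control the sizes of the blocks, we keep a *cursor* at a block boundary, initially at the start. An update that leaves the sequence with length $n$ has three steps.

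1. **Edit.** To insert a letter $a$, cut at its position and add the one-letter block $a$. If the cursor is at that position, put the block to its right. To delete a letter $a$, cut on both sides of it and remove its one-letter block.

2. **Propagate.** Let $T$ be the output of the block preceding the edit, or $\emptyset$ if there is none. If a block follows the edit, its input must change from $T$ to $T\cdot a$, or from $T\cdot a$ to $T$. If $a\in T$, there is nothing to do. Otherwise we must toggle $a$, and also its successor in $T$ if one exists. Handle these toggles one after the other. Give the toggle to that block's machine, give the reported toggle to the next machine, and continue until nothing is reported or the list ends.

3. **Tidy.** Move the cursor $\lceil\sqrt n\rceil+1$ letters to the right, or to the end if fewer letters remain. Cut there, and join the blocks just passed over, if any. If the cursor is now at the end, *return* it to the start.

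After step 2, each output again equals the next input, and step 3 preserves this. So the algorithm is correct.

**Lemma 5.** After each update there are $O(\sqrt n)$ blocks, each of length $O(\sqrt n)$.

*Proof.* The claim is trivial for bounded $n$. So let $q=\lceil3\sqrt n\rceil$ and assume $2q\le n/2$. Consider the last $2q$ updates, which exist because the sequence started empty. During them the length stays between $n/2$ and $3n/2$.

Each of these updates either returns the cursor or reduces the number of letters to its right by at least $\sqrt{n/2}$. Since $q\sqrt{n/2}>3n/2$, the cursor returns during the first $q$ of them and again during the last $q$.

Call a block *recent* if it was inserted or formed by a join during these $2q$ updates, or was obtained by cutting a recent block. From the first return onward, every block to the left of the cursor is recent at the end of each tidying step. So at the second return all blocks are recent, and they remain so.

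Each update creates $O(1)$ blocks, so there are $O(q)$ recent blocks. Each has length at most $\lceil\sqrt{3n/2}\,\rceil+1$. ∎

Now apply Lemma 5 to the state before an update. The update spends $O(\sqrt n)$ time scanning the list and copying letters. It builds $O(1)$ machines for words of length $O(\sqrt n)$, and it performs $O(\sqrt n)$ toggles. All sets involved consist of letters present before or after the update, so Lemma 4 applies with $N=n+2$. The worst-case update time is

$$O(1)\cdot O(\sqrt n\log^4n)+O(\sqrt n)\cdot O(\log^3n)=O(\sqrt n\log^4n).\qquad∎$$

**Remark.** For the bound of [8] alone, even the recursion in Lemma 4 is unnecessary. Compute each $S_i$ directly from its definition, in $O(|B|^2\log N)$ total time, and move the cursor by $\lceil n^{1/3}\rceil+1$ letters. The proof of Lemma 5, with $q=\lceil 3n^{2/3}\rceil$, gives $O(n^{2/3})$ blocks of length $O(n^{1/3})$. The update time is then $O(n^{2/3}\log^3n)$, still deterministic and worst-case.

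## References

1. D. Aldous and P. Diaconis. Hammersley's interacting particle process and longest increasing subsequences. *Probab. Theory Related Fields* 103 (1995).
2. E. Cator and P. Groeneboom. Hammersley's process with sources and sinks. *Ann. Probab.* 33 (2005).
3. A. Chen, T. Chu and N. Pinsker. The dynamic longest increasing subsequence problem. arXiv:1309.7724 (2013).
4. Y. Chen. Min-plus products and dynamic programming with few violations of the adjacent Monge inequalities. arXiv:2611.34733 (2026).
5. F. di Gravina and F. D. Di Gregorio. Deterministic algorithms for range LIS and its relatives. arXiv:2611.40031 (2026).
6. J. Driscoll, N. Sarnak, D. Sleator and R. Tarjan. Making data structures persistent. *J. Comput. Syst. Sci.* 38 (1989).
7. P. Gawrychowski and W. Janczewski. Fully dynamic approximation of LIS in polylogarithmic time. STOC 2021; arXiv:2011.09761.
8. T. Kociumaka and S. Seddighin. Improved dynamic algorithms for longest increasing subsequence. STOC 2021; arXiv:2011.10874.
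9. K. Korogi. Near-linear preprocessing for range weighted longest increasing subsequence queries. arXiv:2610.20983 (2026).
10. M. Mitzenmacher and S. Seddighin. Dynamic algorithms for LIS and distance to monotonicity. STOC 2020.
11. M. Overmars and J. van Leeuwen. Maintenance of configurations in the plane. *J. Comput. Syst. Sci.* 23 (1981).
12. L. Russo. Monge properties of sequence alignment. *Theoret. Comput. Sci.* 423 (2012).
13. A. Tiskin. Fast distance multiplication of unit-Monge matrices. *Algorithmica* 71 (2015).
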